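\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\Id{\mathrm{Id}}
\def\eps{\varepsilon}
\def\NN{\mathcal{N}}
\def\MM{\mathcal{M}}
\def\KK{\mathcal{K}}
\def\LL{\mathcal{L}}
\def\DD{\mathcal{D}}
\def\WW{\mathcal{W}}
\def\GG{\mathcal{G}}
\def\cc{\mathsf{c}}

\begin{document}

\title{The exact condition for $C^{1,1}$ estimates in semilinear elliptic theory, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all bounded measurable functions $f$ for which solutions of
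\[
\Delta u=f(u)\qquad\text{in } B_r\subset\RR^n
\]
obey the scale-invariant interior $C^{1,1}$ estimate. The condition is the same for every $n\ge2$: the truncated Hilbert integrals of $f$ must dominate a square function. The proof rests on an explicit function of the Hessian which, in every dimension, gives an almost conserved quantity across scales.
\end{abstract}

\section{Introduction}

Let $n\ge2$ and let $f$ be a bounded Borel function. The equation
\begin{equation}\label{pro}
\Delta u=f(x,u)
\end{equation}
covers the obstacle problem, the two-phase membrane problem, and a large class of steady planar flows with bounded vorticity. Its solutions lie in $W^{2,p}_{\rm loc}$ for all finite $p$. Whether $p=\infty$ is allowed depends on $f$, and this is the case needed in blow-up arguments. The problem of finding the admissible $f$ is the subject of \cite{Sha16,IMN17}. We solve it for $f=f(u)$, in every dimension and with no hypothesis on $f$ beyond boundedness.

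\subsection{The autonomous theory}

Two mechanisms are known to produce bounded second derivatives. The first is smoothness. Dini continuity of $f$ is enough, and Indrei, Minne and Nurbekyan \cite{IMN17} need it only in $u$, provided that the Newtonian potentials in $x$ are $C^{1,1}$; see \cite{Lia24} for nondivergence operators. The second is monotonicity. Shahgholian \cite{Sha03}, extending Uraltseva's theorem on the two-phase problem \cite{Ura01}, assumes that $\partial_uf\ge-C$ and that $f$ is Lipschitz in $x$. In the negative direction, second derivatives can be unbounded when $f$ jumps downward \cite{AW06,ASW12}, and even when $f=f(u)$ is continuous \cite{KN15}.

The exact condition involves two quantities. Let $f=f(u)$ and let $F$ be a primitive of $f$. The distance from $F$ to affine functions at level $t$ and scale $s$ is
\[
\beta_f(t,s)=\min_{\ell\ \rm affine}\Big(\frac1{s^3}\int_{-s}^s|F(t+\sigma)-\ell(\sigma)|^2\,d\sigma\Big)^{1/2}.
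\]
For $0<a<b$ put
\[
I_f(t;a,b)=\int_a^b\frac{f(t+s)-f(t-s)}{s}\,ds,\qquad
S_f(t;a,b)=\int_a^b\beta_f(t,s)^2\,\frac{ds}s .
\]

\medskip
\textbf{Assumption D.} There are $\kappa,K>0$ such that for every $t\in\RR$,
\begin{equation}\label{D}
I_f(t;a,b)\ge\kappa\,S_f(t;a,b)-K\qquad\text{for all }0<a<b\le1 .
\end{equation}

\begin{thm}\label{main}
Let $n\ge2$ and let $f:\RR\to\RR$ be a bounded Borel function. Then $f$ satisfies \textbf{D} if and only if there is a constant $C$ such that
\begin{equation}\label{est}
\|D^2u\|_{L^\infty(B_{r/2})}\le C\big(1+r^{-2}\osc_{B_r}u\big)
\end{equation}
for every $0<r\le1$ and every solution of $\Delta u=f(u)$ in $B_r\subset\RR^n$.
\end{thm}

Thus the admissible class does not depend on the dimension: an estimate for planar solutions implies one for all solutions. The class is also a convex cone, because $I_f$ is linear in $f$ and $\beta_f$ is a seminorm. Both known mechanisms are special cases. If $f$ is Dini, both sides of \eqref{D} are bounded. If $f$ is nondecreasing, then $\beta_f(t,s)\le f(t+s)-f(t-s)$, and the case $f'\ge -C$ follows by adding a linear function. The square function cannot be dropped, as the example at the end of \S4 shows.

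As in \cite{ASW12,ALS13,IMN17}, we follow the quadratic part $H(r)$ of $u$ as the scale $r$ decreases. Those papers control the size or the sign of each increment. Under \textbf{D} neither is available, and one must exploit cancellation over arbitrarily many scales. The obstruction is that each increment carries a weight depending on the shape of $H(r)$. For $n\ge3$ this shape drifts, and the critical set of the quadratic part can be a subspace of positive dimension. Our main observation is that the weight disappears if the size of $H$ is measured by
\begin{equation}\label{N}
\NN(H)=\int_\RR\Big[1-\big(1-\tfrac12\xi\tr H\big)R_H(\xi)\Big]\frac{d\xi}{\xi^2},\qquad
R_H(\xi)=\begin{cases}\sqrt{\det(\Id+\xi H)}&\text{if }\Id+\xi H>0,\\0&\text{otherwise.}\end{cases}
\end{equation}
We show that while $H(r)$ is large, the sum $\NN(H(r))+\frac12I_f(u(0);r^2,1)$ is conserved up to errors that are quadratic in $\beta_f$. For necessity we compute the quadratic term in the plane. It turns out to be the integrand of Weiss's monotonicity formula (see \cite{MW07}), so it has a sign.

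\subsection{General case: free boundaries and single levels}

Sufficiency holds in a stronger form. Only one level matters at each point, and the equation is needed only off the critical set. By a Dini modulus we mean a nondecreasing $\omega\ge0$ with $\int_0^1\omega(r)\,dr/r<\infty$.

\begin{thm}\label{point}
Let $|f|\le L$ on $\RR$, let $|\Delta u|\le L$ in $B_1$, and suppose that
\[
|\Delta u-f(u)|\le\omega(|x|)\qquad\text{a.e.\ in }\{\nabla u\ne0\},
\]
where $\omega$ is a Dini modulus. If \eqref{D} holds at the level $t=u(0)$, then
\[
|u(x)-u(0)-\nabla u(0)\cdot x|\le C\big(1+\osc_{B_1}u\big)|x|^2\quad\text{in }B_{1/2},\qquad C=C(n,L,\kappa,K,\omega).
\]
Consequently, \eqref{est} holds for \eqref{pro} if $f$ is Dini in $x$, uniformly in $u$, and the functions $f(x,\cdot)$ satisfy \textbf{D} with common constants.
\end{thm}

For Dini coefficients this contains the two-phase and no-sign theorems of \cite{IMN17}, without their Assumption C. It does not cover the rougher dependence on $x$ allowed in \cite{ALS13,IMN17}.

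Theorem \ref{main} concerns a priori estimates: when \textbf{D} fails, its proof gives a sequence of solutions violating \eqref{est}. Under a side condition we obtain a single singular solution. We say that $u$ is $C^{1,1}$ at $y$ if it differs from an affine function by $O(|x-y|^2)$.

\begin{thm}\label{level}
Let $n\geq 2$, let $f$ be a bounded Borel function, and suppose that $\sup_{0<a<1}I_f(t;a,1)<\infty$ for some level $t$. Then every local solution of $\Delta u=f(u)$ is $C^{1,1}$ at every point of $\{u=t\}$ if and only if
\[
\inf_{0<a<1}I_f(t;a,1)>-\infty\qquad\text{and}\qquad S_f(t;0,1)<\infty .
\]
\end{thm}

For any bounded $f$, all three conditions hold at almost every level, by the $L^2$ bounds for the maximal Hilbert transform \cite{Ste93} and for the square function \cite{Dor85}. Hence there is a null set of levels, depending only on $f$, outside of which every solution in every dimension is pointwise $C^{1,1}$.

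\section{Technical tools}

Throughout, $p=200n$ and $\delta=1/100$. We write $g$ for a standard Gaussian vector in $\RR^n$, $\gamma$ for its density, and $\EE$ for expectation. For a symmetric matrix $H$ with eigenvalues $\lambda_i$, we let $|H|$ be the operator norm and put $q_H(x)=\frac12Hx\cdot x$. The compact set $\KK_\Lambda$ consists of those $H$ for which $\lambda_{\max}$ and $-\lambda_{\min}$ lie in $[1/\Lambda,\Lambda]$. In this section constants depend only on $n$ and $\Lambda$. We fix $\zeta\in C_c^\infty(B_{3/4})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$.

We often use the chain rule $\nabla G(v)=h(v)\nabla v$ a.e., which holds when $v\in C^1$ and $G$ is a primitive of a bounded Borel function $h$.

\begin{lem}\label{basic}
Let $u$ have compact support in $B_1$, with $u(0)=0$ and $|\Delta u|\le\eps$. Put $u_r(x)=u(rx)/r^2$ and $H(r)=\EE\,D^2u(rg)$. Then
\begin{equation}\label{Hprime}
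rH'(r)=\EE\big[\Delta u(rg)\,(g\otimes g-\Id)\big].
\end{equation}
Moreover $|\tr H|\le\eps$, $|rH'|\le C\eps$, $|H(r)|\le C\eps$ for $r\ge1$, and
\begin{equation}\label{bmo}
\|u_r-\nabla u_r(0)\cdot x-q_{H(r)}\|_{W^{2,p}(B_1)}\le C\eps .
\end{equation}
\end{lem}

\begin{proof}
Identity \eqref{Hprime} is the heat equation $r\frac d{dr}\EE\phi(rg)=r^2\EE\Delta\phi(rg)$ followed by two integrations by parts. By Calder\'on--Zygmund theory \cite{Ste93}, $\|D^2u\|_{L^2}+[D^2u]_{BMO}\le C\eps$. The first bound settles the case $r\ge1$. The second shows that $H(r)$ is within $C\eps$ of the mean of $D^2u$ over $B_r$. The inequalities of John--Nirenberg and Morrey then give \eqref{bmo}; compare \cite[Lemma 2.2]{IMN17}.
\end{proof}

The next lemma contains the algebra behind the conserved quantity. For indefinite $H$, the set $\Omega_H=\{\xi:\Id+\xi H>0\}$ is a bounded interval containing $0$. Define
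\[
X=X(H)=\frac12\int_{\Omega_H}R_H(\xi)(\Id+\xi H)^{-1}d\xi,\qquad P=XH .
\]
For $\xi\ne0$ let $J_\xi k(\sigma)=\int_0^\infty k(\sigma-y/\xi)e^{-y}dy$, so that
\begin{equation}\label{J}
(J_\xi k)'=\xi(k-J_\xi k).
\end{equation}
For a bounded Borel function $f$ supported in $[-1,1]$, write $f_r(\sigma)=f(r^2\sigma)$ and set
\[
\MM(H,r)=\int_{\Omega_H}R_H(\xi)\,\EE\big[J_\xi f_r(q_H(g))\big]\frac{d\xi}\xi .
\]
The integral converges because $|J_\xi f_r|\le|\xi|\,\|f_r\|_{L^1}$.

\begin{lem}\label{algebra}
For indefinite $H$ we have $\tr P=0$ and $\NN(H)\ge|H|$. The functions $\NN$ and $\MM$ are $C^1$ and, with $q=q_H(g)$,
\begin{align}
\partial_H\NN&=P+\tfrac12(\tr H)X,\label{dN}\\
r\partial_r\MM&=2\,\EE\big[f_r(q)\,Pg\cdot g\big],\label{drM}\\
\partial_H\MM&=\frac12\int_{\Omega_H}R_H\Big\{\EE\big[J_\xi f_r(q)\big](\Id+\xi H)^{-1}+\EE\big[(f_r-J_\xi f_r)(q)\,g\otimes g\big]\Big\}d\xi .\label{dHM}
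\end{align}
For $H\in\KK_\Lambda$ and $r\le1$,
\begin{equation}\label{MI}
|\MM(H,r)+I_f(0;r^2,1)|\le C\|f\|_\infty .
\end{equation}
\end{lem}

\begin{proof}
Write $R=R_H$ and take $H$ diagonal. First,
\[
\tr P=\frac12\int_{\Omega_H} R\sum_i\frac{\lambda_i}{1+\xi\lambda_i}\,d\xi=\int_{\Omega_H}R'\,d\xi=0 .
\]
With $y=\frac12\xi\tr H$ we have $0\le R\le e^y$ and $(1-y)e^y\le1$. Hence the integrand of \eqref{N} is nonnegative. It is bounded near $0$ and equals $\xi^{-2}$ outside $\Omega_H$, so $\lambda_{\max}-\lambda_{\min}\le\NN<\infty$.

For imaginary $s$ put $R(s)=\prod_i(1+s\lambda_i)^{1/2}$. Then
\begin{equation}\label{gauss}
\EE e^{-sq}=\frac1{R(s)},\qquad \EE\big[g_i^2e^{-sq}\big]=\frac1{(1+s\lambda_i)R(s)} .
\end{equation}
Since $|R(s)|\ge c(1+|s|)$, the law of $q$ has a density that is bounded in $L^2$, locally uniformly in $H$. Therefore the expectations in \eqref{drM} and \eqref{dHM} are continuous in $(H,r)$ and are stable under bounded a.e.\ approximation of $f$.

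The function $R$ is continuous in $(H,\xi)$, and in $\Omega_H$ it satisfies
\begin{equation}\label{dR}
\partial_HR=\tfrac12\xi R\,(\Id+\xi H)^{-1},\qquad R\,|(\Id+\xi H)^{-1}|\le C\dist(\xi,\partial\Omega_H)^{-1/2}.
\end{equation}
This uniformly integrable bound allows differentiation under the integral sign and makes the derivatives continuous. Using $\Id-(\Id+\xi H)^{-1}=\xi H(\Id+\xi H)^{-1}$ we obtain \eqref{dN}, and using \eqref{J} we obtain \eqref{dHM}.

It is enough to prove \eqref{drM}, in integrated form, for smooth $f$. By Fourier inversion we may then take $f_r(\sigma)=e^{-s\sigma}$, where $s\ne0$ is imaginary and proportional to $r^2$. In this case $J_\xi f_r=\xi f_r/(\xi-s)$, so
\[
\MM=\int_{\Omega_H}\Theta\,d\xi,\qquad\Theta=\frac{R(\xi)}{(\xi-s)R(s)} .
\]
Logarithmic differentiation gives
\[
s\,\partial_s\Theta+\partial_\xi(\xi\Theta)=\frac{R(\xi)}{2R(s)}\sum_i\frac{\lambda_i}{(1+\xi\lambda_i)(1+s\lambda_i)} .
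\]
Integrate over $\Omega_H$. The second term drops out because $R$ vanishes at the endpoints. By \eqref{gauss} the right side becomes $\EE[e^{-sq}Pg\cdot g]$. Since $r\partial_r=2s\partial_s$, this is \eqref{drM}.

Finally, $|R(\xi)-\chi_{(-1,1)}(\xi)|\le C|\xi|$, and $|J_\xi f_r(q)-J_\xi f_r(0)|\le2\|f\|_\infty|\xi q|$ by \eqref{J}. So up to $C\|f\|_\infty$, the quantity $\MM$ equals
\[
\int_{-1}^1J_\xi f_r(0)\frac{d\xi}\xi=-\int_0^\infty e^{-y}\int_{r^2y}^\infty\frac{f(s)-f(-s)}s\,ds\,dy .
\]
This proves \eqref{MI}, because $\int_0^\infty e^{-y}|\log y|\,dy<\infty$.
\end{proof}

The numbers $\beta_f$ control only a negative norm of $f$. We need to transfer such a norm to a composition $h(v)$, where $v$ is close to a quadratic form that may be degenerate. For a bounded Borel function $h$ with primitive $G$, $G(0)=0$, put
\[
\|h\|_*=\sup_{s>0}\ \min(s,1/s)^\delta\Big(\frac1{s^3}\int_{-s}^sG^2\Big)^{1/2}.
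\]
Note that $\|h(M^2\cdot)\|_*\le M^{2\delta}\|h\|_*$ for $M\ge1$.

\begin{lem}\label{cancel}
Let $H\in\KK_\Lambda$ and $|h|\le1$. Then $\|G(q_H)\|_{L^2(B_1)}\le C\|h\|_*$. Suppose in addition that $0<d,\eps\le1$ and
\[
\|h\|_*\le d^{5/3},\qquad\|v-q_H\|_{C^1(B_1)}\le d,\qquad\|D^2v\|_{L^p(B_1)}\le\Lambda .
\]
Let $|\psi|\le\eps$ in $B_1$, with $\psi=h(v)$ a.e.\ in $\{\nabla v\neq0\}$. Then:
\begin{itemize}
\item[i.] $\|\psi\|_{W^{-1,2}(B_1)}\le Cd^{5/3}$;
\item[ii.] the Newtonian potential $W$ of $\zeta\psi$ satisfies $|\nabla W|\le C(\eps+d^{1/20})d$ in $B_1$.
\end{itemize}
\end{lem}

\begin{proof}
Take $H$ diagonal, and let $x'\in\RR^2$ be the coordinates belonging to $\lambda_{\max}$ and $\lambda_{\min}$. Put $\rho=|Hx|$, so that $|x'|\le\Lambda\rho$, and put $d_0=2\sqrt n\,d$.

For $\sigma\ge d_0$ consider the shell $\Sigma_\sigma=B_1\cap\{\sigma\le\rho<2\sigma\}$, on which $|v|\le2\sigma$. It is covered by the $2n$ convex sets
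\[
B_1\cap\{\pm\lambda_ix_i\ge\sigma/\sqrt n,\ |x'|\le2\Lambda\sigma\}.
\]
On each of them $\pm\partial_iv\ge\sigma/(2\sqrt n)$, and the variables other than $x_i$ range over a set of measure at most $C\sigma$. Changing variables from $x_i$ to $v$ gives
\begin{equation}\label{shell}
\|G(v)\|_{L^2(\Sigma_\sigma)}\le C\|G\|_{L^2(-2\sigma,2\sigma)}\le C\|h\|_*\,\sigma^{3/2-\delta}.
\end{equation}
For $v=q_H$ this holds for all $\sigma>0$, and a dyadic sum gives the first claim.

Let $\chi$ be a cutoff in $\rho$ that vanishes for $\rho\le d_0$ and equals $1$ for $\rho\ge2d_0$. Set $Z=\chi\nabla v/|\nabla v|^2$, so that $\chi\psi=Z\cdot\nabla G(v)$. For $\phi\in W_0^{1,2}(B_1)$, integration by parts gives
\begin{equation}\label{parts}
\Big|\int\psi\phi\Big|\le\eps\int_{|x'|\le Cd}|\phi|+C\int_{\rho\ge d_0}|G(v)|\Big(\frac{|\nabla\phi|}\rho+\frac{(1+|D^2v|)|\phi|}{\rho^2}\Big).
\end{equation}

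i. Let $\|\nabla\phi\|_{L^2}\le1$. The embedding $W^{1,2}\subset L^{10}$ on the planes parallel to the $x'$-plane gives $\|\phi\|_{L^2(|x'|\le\sigma)}\le C\sigma^{4/5}$. So the first term of \eqref{parts} is at most $Cd^{9/5}$. Interpolating with $\|\phi\|_{L^{2n/(n-1)}}\le C$ and using H\"older's inequality, we get
\[
\|(1+|D^2v|)\phi\|_{L^2(\Sigma_\sigma)}\le C\sigma^{\frac45(1-2n/p)}\le C\sigma^{3/4}.
\]
By \eqref{shell}, the shell $\Sigma_\sigma$ contributes at most $Cd^{5/3}\sigma^{1/4-\delta}$ to the second term. These bounds are summable over dyadic $\sigma\le\Lambda$.

ii. Since $G$ is $1$-Lipschitz and $G(0)=0$, we have $|G(s)|^3\le8\int_{-|s|}^{|s|}G^2$. Thus on $\{\rho\ge d_0\}$,
\[
|G(v)|\le Cd^{10/9}\rho^{1-\delta}\le Cd^{10/9-\delta}\rho .
\]
Fix $y\in B_1$. The ball $B_{2d}(y)$ contributes at most $C\eps d$ to $\nabla W(y)$. The rest has the form $\int\psi\phi$, where $\phi$ is supported in $B_1$ and
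\[
|\phi|\le C(|x-y|+d)^{1-n},\qquad|\nabla\phi|\le C(|x-y|+d)^{-n}.
\]
The integral of $|\phi|$ in the variables other than $x'$ is at most $C/(|x'-y'|+d)$. Hence the first term of \eqref{parts} is at most $C\eps d$. Also $|\nabla\phi|$ and $|\phi|/\rho$ have integrals at most $C\log(2/d)$ over $\{\rho\ge d_0\}$. Since $|\phi|/\rho\le Cd^{-n}$ there, H\"older's inequality bounds the second term of \eqref{parts} by
\[
Cd^{10/9-\delta-n/p}\log(2/d)\le Cd^{21/20}.\qedhere
\]
\end{proof}

\section{$C^{1,1}$ regularity: sufficiency}

The heart of the paper is the following conservation law. It holds for every small $f$, whether or not \textbf{D} is satisfied.

\begin{prop}\label{conserve}
For $\Lambda_0>1$ there are $\eps_0,C>0$, depending only on $n$ and $\Lambda_0$, with the following property. Let $\eps\le\eps_0$ and let $u$ be as in Lemma \ref{basic}. Let $f$ be supported in $[-1,1]$ with $|f|\le\eps$, and assume
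\[
|\Delta u-f(u)|\le\eps\,\omega(|x|)\qquad\text{a.e.\ in }\{\nabla u\ne0\},
\]
where $\omega\le2$ is a Dini modulus on $(0,\infty)$. Suppose that $0<r_2<r_1\le1$, that $|\nabla u(0)|\le\eps r_2$, and that $1\le|H(r)|\le\Lambda_0$ on $[r_2,r_1]$. Then
\[
\Big|\NN(H(r_2))-\NN(H(r_1))+\tfrac12I_f(0;r_2^2,r_1^2)\Big|\le C\,S_f(0;r_2^2,r_1^2)+C\eps\Big(1+\int_0^1\omega\,\frac{dr}r\Big).
\]
\end{prop}

\begin{proof}
Since $|\tr H|\le\eps$, there is $\Lambda=\Lambda(n,\Lambda_0)$ such that, for $r\in[r_2,r_1]$, all matrices within $C\eps$ of $H(r)$ lie in $\KK_\Lambda$. Write $\beta(s)=\beta_f(0,s)$ and take $F(0)=0$.

\medskip
\emph{Step 1: an envelope.} We use a device similar to Tao's frequency envelopes \cite{Tao01}. Let $E(\rho)=\beta(\rho^2)^2+\eps\omega(\rho)$ for $\rho\in[r_2,r_1]$, and $E(\rho)=\eps$ otherwise. Define $\eta(r)>0$ by
\[
\eta(r)^2=\int_0^\infty\min(\rho/r,r/\rho)^\delta E(\rho)\,\frac{d\rho}\rho .
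\]
Then $\eta\le C\sqrt\eps$ everywhere, $\eta\ge c\sqrt\eps$ outside $(r_2,r_1)$, and
\begin{equation}\label{slow}
\eta(Mr)\le\max(M,1/M)^{\delta/2}\eta(r)\qquad(M>0).
\end{equation}
We have $\beta\le\eps$, and $s^{3/2}\beta(s)$ and $\omega$ are nondecreasing. It follows that
\begin{equation}\label{dom}
\beta(r^2)^2+\eps\omega(r)\le C\eta(r)^2\quad(r>0),\qquad|\nabla u_r(0)|\le C\eta(r)^2\quad(r\ge r_2).
\end{equation}
By Fubini's theorem,
\begin{equation}\label{sum}
\int_{r_2}^{r_1}\eta^2\,\frac{dr}r\le C\,S_f(0;r_2^2,r_1^2)+C\eps\Big(1+\int_0^1\omega\,\frac{dr}r\Big).
\end{equation}

Let $\ell_r$ be the affine function attaining $\beta(r^2)$, and let $\mu(r)$ be its slope. This slope is a weighted mean of $f$, so $|\mu|\le\eps$. For $r/2\le r'\le r$ we have $|\ell_r-\ell_{r'}|\le Cr^2\eta(r)$ on $[-r^2,r^2]$, and $\ell_r(0)\to0$ as $r\to0$. Telescoping with \eqref{slow} gives
\[
|\ell_r(0)|\le Cr^2\eta(r),\qquad|\mu(Mr)-\mu(r)|\le C\max(M,1/M)^{\delta/2}\eta(r).
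\]
Therefore
\begin{equation}\label{star}
\|f_r-\mu(r)\|_*\le C\eta(r).
\end{equation}

\emph{Step 2: approximation in $C^1$.} Let $d_\infty(r)$ be the minimum of $\|u_r-q_A\|_{C^1(B_1)}$ over symmetric $A$ with $\tr A=\mu(r)$. We claim that
\begin{equation}\label{dinf}
d_\infty(r)\le C\eta(r)^{3/5}\qquad(r\ge r_2).
\end{equation}
By \eqref{bmo}, $d_\infty\le C\eps$, and the minimizer $A$ is within $C\eps$ of $H(r)$.

Let $r\in[r_2,r_1]$ and put $w=u_r-q_A$, $h=f_r-\mu(r)$ and $d=d_\infty(r)+C\eta(r)^{3/5}$. Then $d\le C\eps^{3/10}$. Define $\psi=h(u_r)$ where $\nabla u_r\ne0$, and $\psi=\Delta w$ elsewhere. Then $|\psi|\le2\eps$, and $|\Delta w-\psi|\le C\eta(r)^2$ in $B_1$. By \eqref{star} and Lemma \ref{cancel}.ii, the Newtonian potential $W$ of $\zeta\Delta w$ satisfies $|\nabla W|\le o(1)d$, where $o(1)\to0$ as $\eps\to0$.

The function $w-W$ is harmonic in $B_{1/2}$. Its gradient is at most $2d$ there, and at most $o(1)d$ at the origin by \eqref{dom}. Hence, for $\theta\le1/4$ and some trace-free $A'$,
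\[
|\nabla w(x)-A'x|\le(C\theta^2+o(1))\,d\qquad\text{in }B_\theta .
\]
We rescale, use $w(0)=0$, and adjust the trace from $\mu(r)$ to $\mu(\theta r)$. This gives
\[
d_\infty(\theta r)\le(C\theta+o(1)/\theta)\,d_\infty(r)+C_\theta\,\eta(r)^{3/5}.
\]
Choose $\theta$, and then $\eps_0$, so that the first factor is at most $\theta^\delta/2$. By \eqref{slow}, the ratio $d_\infty/\eta^{3/5}$ at $\theta r$ is at most half its value at $r$, plus a constant. The ratio is bounded for $r\ge\max(r_2,\theta r_1)$, where $\eta\ge c\sqrt\eps$. Induction gives \eqref{dinf}.

\medskip
\emph{Step 3: approximation in $W^{1,2}$.} By \eqref{dinf} and Lemma \ref{cancel}.i,
\[
\|\Delta u_r-\mu(r)\|_{W^{-1,2}(B_1)}\le C\eta(r)\qquad\text{for }r\in[r_2,r_1].
\]
Let $d_2(r)$ be the distance in $W^{1,2}(B_1)$ from $u_r$ to the polynomials of degree at most two with Laplacian $\mu(r)$. Harmonic replacement gives $d_2(\theta r)\le C\theta d_2(r)+C_\theta\eta(r)$. As in Step 2, we conclude that $d_2\le C\eta$ for $r\ge r_2$.

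Write the optimal polynomial as $a_r+b_r\cdot x+q_{A_r}$. For $\max(r_2,r/2)\le r'\le r$,
\[
|a_r-(r'/r)^2a_{r'}|+|b_r-(r'/r)b_{r'}|+|A_r-A_{r'}|\le C\eta(r).
\]
At $r=r_2$ we have $|a_r|+|b_r|\le C\eps\le C\eta(r_2)$, by \eqref{bmo}. Telescoping gives $|a_r|+|b_r|\le C\eta(r)$ for all $r\ge r_2$, and $|A_{Mr}-A_r|\le CM^\delta\eta(r)$ for $M\ge1$. Since
\[
H(r)-A_r=\EE\big[(u_r-q_{A_r})(g)\,(g\otimes g-\Id)\big],
\]
it follows that $|H(r)-A_r|\le C\eta(r)$.

From now on fix $r\in[r_2,r_1]$, and write
\[
\eta=\eta(r),\quad H=H(r),\quad q=q_H,\quad w=u_r-q,\quad h=f_r-\tr H .
\]
Let $G$ be the primitive of $h$ with $G(0)=0$. Combining the above with \eqref{dinf}, we have for all $M\ge1$
\begin{equation}\label{wM}
\|u_{Mr}-q\|_{W^{1,2}(B_1)}+|H(Mr)-H|\le CM^\delta\eta,\qquad\|u_{Mr}-q\|_{C^1(B_1)}\le CM^\delta\eta^{3/5}.
\end{equation}
In particular $\|w\|_{W^{1,2}(B_M)}\le CM^{n+3}\eta$. In \eqref{Hprime} we may replace $\Delta u(rg)$ by $\Delta w(g)$ and integrate by parts. Together with \eqref{star} and $\tr A_r=\mu(r)$, this yields
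\begin{equation}\label{small}
|rH'(r)|+\|h\|_*\le C\eta .
\end{equation}

Let $\lambda\in[0,1]$. We apply Lemma \ref{cancel}.i to $v=q+\lambda(u_{Mr}-q)$ and $h(M^2\cdot)$, with $d=CM\eta^{3/5}$. If $d\le1$, its hypotheses follow from \eqref{wM}, \eqref{small} and \eqref{bmo}. If $d>1$, its conclusion is trivial. Using a dyadic partition of unity and the decay of $\gamma$, we obtain
\begin{equation}\label{gcancel}
\Big|\int h(q+\lambda w)\,\phi\,\gamma\Big|\le C_m\,\eta\,\sup_{M\ge1}M^{-m}\|\phi\|_{W^{1,2}(B_M)}
\end{equation}
for every $m$. In the same way, the first claim of Lemma \ref{cancel} gives $\int G(q)^2\gamma\le C\eta^2$.

\medskip
\emph{Step 4: the errors are quadratic.} Put $Y=\gamma\,Xx$, so that $\gamma\,Px\cdot x=Y\cdot\nabla q$. Since $\tr P=0$, identity \eqref{Hprime} gives
\[
\tr(P\,rH')=\int\Delta w\;Y\cdot\nabla u_r-\int\Delta w\;Y\cdot\nabla w .
\]
The last integral equals $\int\frac12|\nabla w|^2\dv Y-DY\nabla w\cdot\nabla w$, which is $O(\eta^2)$. By the equation, \eqref{slow} and \eqref{dom},
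\[
|\Delta w\,\nabla u_r-\nabla G(u_r)|\le C(1+|x|)\,\eta^2\,|\nabla u_r| .
\]
Hence $\tr(P\,rH')=-\int G(u_r)\dv Y+O(\eta^2)$. Now
\[
G(u_r)-G(q)=\int_0^1h(q+\lambda w)\,w\,d\lambda .
\]
By \eqref{gcancel} with $\phi=w\dv Y/\gamma$, replacing $G(u_r)$ by $G(q)$ costs $O(\eta^2)$. Integrating by parts back, and using $\tr P=0$ and \eqref{drM}, we get
\begin{equation}\label{first}
\tr(P\,rH')=\int h(q)\,Y\cdot\nabla q+O(\eta^2)=\tfrac12r\partial_r\MM+O(\eta^2).
\end{equation}

Next, insert $f_r=\tr H+h$ in \eqref{dHM}. The constant contributes exactly $(\tr H)X$. To estimate the contribution of $h$, note that $J_\xi h=\xi(G-J_\xi G)$ by \eqref{J}. By \eqref{small}, $\int_{-s}^s|G|\le C\eta s^{2+\delta}$ for $s\ge1/\Lambda$. So for $|\xi|\le\Lambda$,
\[
|\xi J_\xi G(\sigma)|\le\xi^2\int|G(\sigma')|e^{-|\xi||\sigma-\sigma'|}d\sigma'\le C\eta\,|\xi|^{-\delta}(1+|\sigma|)^3 .
\]
Therefore $\EE[|J_\xi h(q)|(1+|g|^2)]\le C\eta|\xi|^{-\delta}$. Also $|\EE[h(q)\,g\otimes g]|\le C\eta$ by \eqref{gcancel}. In view of \eqref{dR},
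\begin{equation}\label{second}
\partial_H\MM=(\tr H)X+O(\eta).
\end{equation}

By \eqref{dN} and \eqref{second}, $\partial_H(\NN-\frac12\MM)=P+O(\eta)$. With \eqref{small} and \eqref{first}, this gives
\[
\Big|r\frac d{dr}\Big[\NN(H(r))-\tfrac12\MM(H(r),r)\Big]\Big|\le C\eta(r)^2 .
\]
Integrate over $[r_2,r_1]$ and use \eqref{sum} and \eqref{MI}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{point}}]
After translating $f$ we may assume $u(0)=0$. Let
\[
\Lambda_0=1+\max\{\NN(H):|H|=1,\ |\tr H|\le1/2\},
\]
a dimensional constant. Let $\eps>0$ be small, and put $T=C_n(1+L+\osc u)/\eps$ with $C_n$ large. Replace $u$ by $\zeta u/T$ and $f(s)$ by $f(Ts)\chi_{[-1,1]}(s)/T$. Replace $\omega$ by $\min(\omega,2)$ on $(0,1/2)$ and by $2$ elsewhere. Then $u$ and $f$ are as in Proposition \ref{conserve}, and \eqref{D} becomes
\begin{equation}\label{DT}
I_f(0;a,b)\ge\kappa T\,S_f(0;a,b)-\frac{K+(2L+\kappa L^2)\log T}T\qquad(0<a<b\le1).
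\end{equation}
By \eqref{bmo}, it suffices to bound $H(r)$ for all $r$, for one $\eps$ depending only on $n,L,\kappa,K,\omega$.

\emph{Large scales.} We claim that $|H(r)|<\Lambda_0$ for $r\ge|\nabla u(0)|/\eps$. Recall that $|H(r)|\le C\eps$ for $r\ge1$. If the claim fails, there is an interval $[r_2,r_1]$ as in Proposition \ref{conserve} with $|H(r_1)|=1$ and $|H(r_2)|=\Lambda_0$. Since $\NN(H)\ge|H|$, the proposition and \eqref{DT} give
\[
1\le\NN(H(r_2))-\NN(H(r_1))\le\big(C-\tfrac12\kappa T\big)S_f(0;r_2^2,r_1^2)+o(1)
\]
as $\eps\to0$. This is impossible for small $\eps$, because $T\ge1/\eps$. If $\nabla u(0)=0$, we are done.

\emph{Small scales.} Suppose that $\nabla u(0)$ is a positive multiple of $e_n$. Put $\rho=c|\nabla u(0)|\le1$, where $c=c(n)$ is small. For $r\ge\rho$ and small $\eps$,
\[
|H(r)|\le\Lambda_0+C\eps\log\frac1{c\eps}\le2\Lambda_0 .
\]
The function $v=u_\rho$ has $\partial_nv(0)=1/c$, and $\|D^2v\|_{L^p(B_1)}\le C\Lambda_0$ by \eqref{bmo}. So $\nabla v$ is bounded in $C^{1/2}$, and we can fix $c$ so that $\partial_nv\ge1$ in $B_1$. There $\Delta v=f_\rho(v)+\mathcal E$ with $|\mathcal E|\le\omega(|x|)$.

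We use the divergence form equation for quotients of derivatives, as in \cite{BCN97}; its hodograph version appears in \cite{KN15}. Write $v_i=\partial_iv$, and let $y^i=v_i/v_n$ for $i<n$. In the sense of distributions,
\[
\dv(v_n^2\nabla y^i)=\partial_i(v_n\Delta v)-\partial_n(v_i\Delta v)=\partial_i(v_n\mathcal E)-\partial_n(v_i\mathcal E).
\]
The first equality holds for all $v\in W^{2,p}$, by approximation. The second holds because $f_\rho(v)\nabla v$ is a gradient.

By Lemma \ref{basic}, $(\fint_{B_r}|\nabla y^i|^2)^{1/2}\le C\log(2/r)$. Freezing the coefficient at the origin, we get
\[
\Delta y^i=\dv V,\qquad\Big(\fint_{B_r}|V|^2\Big)^{1/2}\le C\big(r^{1/4}+\omega(r)\big).
\]
Let $\phi(r)$ be the $L^2$ mean oscillation of $\nabla y^i$ on $B_r$. Harmonic replacement gives $\phi(\theta r)\le\frac12\phi(r)+C(r^{1/4}+\omega(r))$ for some $\theta=\theta(n)$. Hence $\sum_j\phi(\theta^j)\le C$, and so $\fint_{B_r}|\nabla y^i|^2\le C$ for all $r\le1$.

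Now $D^2v\,(e_i-y^ie_n)=v_n\nabla y^i$. This controls the symmetric matrix $D^2v$ on the hyperplane $(\nabla v)^\perp$, and the remaining entry is controlled by the trace $\Delta v$. Thus $\fint_{B_r}|D^2v|^2\le C$ for $r\le1$, and \eqref{bmo} bounds $H$ at the scales below $\rho$.

For the last assertion of the theorem, let $x_0\in B_{r/2}$ and $\rho=r/2$. Apply the first assertion to $u(x_0+\rho x)/\rho^2$ and $f(x_0,\rho^2\,\cdot)$. This rescaling preserves \eqref{D}. The resulting bound controls $D^2u(x_0)$ wherever $u$ has a second order Taylor expansion, which is almost everywhere.
\end{proof}

\begin{rem}
One computes $\NN(\mathrm{diag}(1,1,-2))=3\sqrt3$. For $f=-\chi_{\{u>0\}}$ we have $-\frac12I_f(0;r^2,1)=\log(1/r)$. The conserved quantity therefore matches the growth rate $\frac{\sqrt3}9\log(1/r)$ of the axially symmetric singularity in \cite{ASW12}.
\end{rem}

\section{$C^{1,1}$ regularity: necessity}

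A planar solution is also a solution in $\RR^n$, so in this section $n=2$. We assume $|f|\le1$, which is achieved by dilating $x$. All constants are absolute, and $\beta(s)=\beta_f(0,s)$.

\subsection{Growth of planar saddles}

\begin{lem}\label{exist}
For every $T>0$ there is a function $u$ on $B_1$, even in each variable, with $u(0)=0$, $|\Delta u|\le1$,
\[
\|u-T(x_1^2-x_2^2)\|_{C^1(B_1)}\le C,\qquad\text{and}\qquad\Delta u=f(u)\ \text{ a.e.\ in }\{\nabla u\ne0\}.
\]
\end{lem}

\begin{proof}
For continuous $f$, apply Schauder's fixed point theorem, on the continuous functions even in each variable, to the map
\[
u\mapsto T(x_1^2-x_2^2)+W-W(0),\qquad\Delta W=f(u),\quad W|_{\partial B_1}=0 .
\]
In general, mollify $f$. A subsequence of the solutions converges in $C^1$ and weakly in $W^{2,p}$, and the identity $\Delta u\,\nabla u=\nabla F(u)$ passes to the limit.
\end{proof}

Fix such a $u$. Use the coordinates $(z,\theta)$, where $z=\log(1/|x|)$ and $\theta$ is the polar angle. From now on $\nabla$ and $\dv$ refer to these coordinates. We write $\langle\cdot\rangle$ for the mean in $\theta$, and $\iint$ for $\int\langle\cdot\rangle\,dz$. With $u=e^{-2z}v$,
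\[
\Delta u=\LL v:=v_{zz}-4v_z+v_{\theta\theta}+4v .
\]
Let $\cc=\cos2\theta$. Let $\tau(z)$ and $m(z)$ be the convolutions of $2\langle\cc v\rangle$ and $\langle v\rangle$ with a fixed mollifier supported in $(-1,1)$. Put
\[
\bar v=\tau\cc+m,\qquad w=v-\bar v,\qquad s(z)=\tau(z)e^{-2z}.
\]
Apply \eqref{bmo} to a cutoff of $u-T(x_1^2-x_2^2)$ and use the symmetry. We find that $\tau(5)=T+O(1)$, that $m$, $\tau'$ and all their derivatives are bounded for $z\geq2$, and that $w$ is bounded in $W^{2,p}$ on unit strips. Consequently, where $\tau$ is large we have $\nabla u\ne0$, $\LL v=f(u)$, $|\tau'|\le\tau/2$ and $1\le-(\log s)'\le3$.

\begin{prop}\label{plane}
There are $T_0,c_1,C_1>0$ such that if $5\le z_1<z_2$ and $T_0\le\tau\le M$ on $[z_1,z_2]$, then
\[
\tau(z_2)-\tau(z_1)\ge-\frac1{4\pi}I_f\big(0;s(z_2),s(z_1)\big)+\frac{c_1}M\,S_f\big(0;s(z_2),s(z_1)\big)-C_1 .
\]
\end{prop}

\begin{proof}
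Write $I=I_f(0;s(z_2),s(z_1))$, and introduce the bounded functions
\[
\DD=\langle v_z^2\rangle,\qquad\WW=\langle w^2+|\nabla w|^2+\bar v_z^2+\bar v_{zz}^2\rangle .
\]
We use $\simeq$ for equality up to an error $C+C\int_{z_1}^{z_2}\WW\tau^{-2}dz$. Let $\chi(z)$ be a cutoff equal to $1$ on $[z_1,z_2]$ and supported in $[z_1-1,z_2+1]$.

\medskip
\emph{Step 1: a flux identity.} Put
\[
U=e^{-2z}\bar v,\qquad\alpha=-m/\tau,\qquad\nu=\sqrt{1-\alpha^2},\qquad\Psi=\frac{\sin2\theta}\nu .
\]
Then $U=s(z)(\cc-\alpha)$. The identity $\cc\nu^2-\alpha\sin^22\theta=(\cc-\alpha)(1+\alpha\cc)$ gives
\[
U_\theta\Psi_z-U_z\Psi_\theta=U\,\Xi,\qquad\Xi=\frac{2\cc}\nu\Big(2-\frac{\tau'}\tau\Big)+\frac{2\alpha'(1+\alpha\cc)}{\nu^3}.
\]
Let $\Phi'(\sigma)=f(\sigma)/\sigma$ on each half-line, with $\Phi(\pm1)=0$. Where $U\ne0$,
\[
f(U)\,\Xi=\dv\big(\Phi(U)\,(-\Psi_\theta,\Psi_z)\big).
\]
The curve $U=0$ divides the rectangle $(z_1,z_2)\times(0,\pi/2)$ into two regions. We have $\Psi=1$ on this curve and $\Psi=0$ for $\theta=0,\pi/2$. So in each region the vector field has flux only through $z=z_1$ and $z=z_2$. On these sides, $\Phi(U)=\Phi(\pm s(z))+O(|\log|\cc-\alpha||)$ where $\pm U>0$, and $\Psi_\theta$ has integral $\pm1$ over that part. The divergence theorem and the symmetry give
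\begin{equation}\label{flux}
\iint\chi f(U)\,\Xi=\frac2\pi I+O(1).
\end{equation}
Here one first takes $f$ smooth and vanishing near $0$. The general case follows by bounded a.e.\ approximation, with $U$ fixed.

\medskip
\emph{Step 2: from $U$ to $u$.} Let $N=e^{2z}\nabla U=(\bar v_z-2\bar v,\bar v_\theta)$, so that $|N|=2\tau+O(1)$. Write
\begin{equation}\label{Xi}
\Xi=\frac{4\cc}\nu-\frac{2\bar v_z}\tau+\Xi_2=\frac{4\bar v-2\bar v_z}\tau+\Xi_1 .
\end{equation}
Then $\Xi_1$ and its derivatives are $O(1/\tau)$. The term $\Xi_2$ is a linear combination of $\tau'$ and $m'$ whose coefficients, with their derivatives, are $O(1/\tau^2)$. Put
\[
V_1=\Xi_1\frac{N}{|N|^2},\qquad V=(-2/\tau,0)+V_1,\qquad Y=\chi e^{2z}V .
\]
Then $Y\cdot\nabla U=\chi\Xi$ and $(u-U)Y=\chi wV$. Integration by parts gives
\begin{equation}\label{swap}
\iint\chi f(U)\,\Xi=\iint f(u)\big[\chi\Xi+\dv(\chi wV)\big]+\mathcal R,
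\end{equation}
where $\mathcal R=\iint[F(u)-F(U)-f(u)(u-U)]\dv Y$.

We claim that $\mathcal R\simeq0$. Keeping $u$ and $U$ fixed, we may assume that $f$ is smooth. Put $U^\lambda=U+\lambda(u-U)$, $N^\lambda=e^{2z}\nabla U^\lambda$ and $\psi=e^{-2z}\dv Y$. Then $|N^\lambda|=2\tau+O(1)$ and $|\psi|+|\nabla\psi|\le C/\tau$. By Taylor's formula,
\[
\mathcal R=-\int_0^1\lambda\iint\psi\,w^2\,\frac{N^\lambda}{|N^\lambda|^2}\cdot\nabla f(U^\lambda)\;d\lambda .
\]
Integrate by parts and use $|f|\le1$. This bounds $|\mathcal R|$ by the integral of
\[
C\tau^{-2}\big(|w||\nabla w|+w^2(1+|D^2w|)\big)
\]
over the support of $\chi$. The claim follows from Sobolev's inequality on unit strips.

\medskip
\emph{Step 3: the second order term.} In \eqref{swap} we substitute
\[
f(u)=\LL v=4m+\GG,\qquad\GG=\bar v_{zz}-4\bar v_z+\LL w .
\]
Note that $\GG$ is bounded. There are three contributions.

First, $V_1$ and its derivatives are $O(\tau^{-2})$, so
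\[
\iint\LL v\,\dv(\chi wV_1)\simeq0 .
\]
Indeed, the term $4m$ is integrated by parts once. The term $w_{zz}+w_{\theta\theta}$ is integrated by parts as in Step 4 of Proposition \ref{conserve}, leaving only products of $w$ and $\nabla w$. The other terms are estimated directly.

Second, integrating the term $4m$ by parts,
\[
-\iint\LL v\;\partial_z\Big(\frac{2\chi w}\tau\Big)\simeq\iint\frac\chi\tau\,(8m'w-2\GG w_z).
\]

Third, we have $4m\langle\Xi\rangle=8m\alpha'/\nu^3=-8\tau(1/\nu)'$, and
\[
\frac4\nu\langle\cc\,\GG\rangle=-\frac{8\tau'}\nu+\frac4\nu\,\frac d{dz}\Big(\frac{\tau'}2+\langle\cc\,(w_z-4w)\rangle\Big).
\]
The last term is negligible after an integration by parts, because $|(1/\nu)'|\le C\WW^{1/2}\tau^{-2}$. The same is true of $\GG\,\Xi_2$, because $|\Xi_2|+|\nabla\Xi_2|\le C\WW^{1/2}\tau^{-2}$. By \eqref{Xi},
\[
\iint\chi\,\LL v\;\Xi\simeq\iint\chi\Big(-8\Big(\frac\tau\nu\Big)'-\frac2\tau\,\GG\bar v_z\Big).
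\]

To add these up we use the energy identity
\[
\langle\GG v_z\rangle=-4\DD+4m'\langle w\rangle+\frac d{dz}\Big\langle\tfrac12v_z^2-\tfrac12v_\theta^2+2(v-m)^2\Big\rangle .
\]
Since $\cc_{\theta\theta}+4\cc=0$, the last mean equals $\langle\frac12v_z^2-\frac12w_\theta^2+2w^2\rangle$. It is therefore $O(\WW)$, and its derivative, multiplied by $\chi/\tau$, has negligible integral. The terms $m'\langle w\rangle$ cancel, and we are left with
\[
\frac2\pi I\simeq\int\chi\Big(-8\Big(\frac\tau\nu\Big)'+\frac{8\DD}\tau\Big)dz .
\]
Since $\tau/\nu=\tau+O(1)$, this reads
\begin{equation}\label{growth}
\tau(z_2)-\tau(z_1)\simeq-\frac I{4\pi}+\int_{z_1}^{z_2}\frac\DD\tau\,dz .
\end{equation}

\emph{Step 4: $\DD$ controls $\beta$ and $\WW$.} Let $z_0\in[z_1,z_2]$, $s_0=s(z_0)$, $\hat u=u/s_0$ and $\Sigma=\{|z-z_0|<2\}$. On $\Sigma$, the function $\hat u$ is bounded in $W^{2,p}$ and $|\nabla\hat u|\ge c$. A local change of variables gives $\|k(\hat u)\|_{L^2(\Sigma)}\le C\|k\|_{L^2(-C,C)}$. Integrating by parts against $\nabla\hat u/|\nabla\hat u|^2$, we obtain for Lipschitz $k$
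\begin{equation}\label{nondeg}
\Big|\iint k'(\hat u)\,\phi\Big|\le C\|k\|_{L^2(-C,C)}\|\phi\|_{W^{1,2}},\qquad\phi\in W_0^{1,2}(\Sigma).
\end{equation}
Fix a cutoff $\zeta_0(z)\ge0$ supported in $\Sigma$ and equal to $1$ for $|z-z_0|\le1$.

Let $w^\perp$ be the part of $v$ orthogonal to $1$ and $\cc$. By symmetry it contains only the modes $\cos2j\theta$ with $j\ge2$, so $16\langle(w^\perp)^2\rangle\le\langle(w^\perp_\theta)^2\rangle$. Test $\LL v=f(u)$ with $\zeta_0^2w^\perp$. Since $\langle w^\perp\rangle=0$, we may subtract any constant from $f$ before using \eqref{nondeg}. This gives
\[
\|\zeta_0\nabla w^\perp\|_{L^2}\le C\|v_z\|_{L^2(\Sigma)}+C\beta(Cs_0).
\]
The remaining terms of $\WW$ are controlled by $v_z$, by the definition of $\tau$ and $m$. Hence
\begin{equation}\label{WD}
\int_{z_0-1}^{z_0+1}\WW\,dz\le C\int_{z_0-2}^{z_0+2}\DD\,dz+C\beta(Cs_0)^2 .
\end{equation}

By duality, $\beta(s_0)$ is the supremum of $\int f(s_0\sigma)\varphi(\sigma)\,d\sigma$ over all $\varphi\in W_0^{1,2}(-1,1)$ with $\int\varphi=0$ and $\|\varphi'\|_{L^2}\le1$. Define a particular test function $\varphi_0$ by requiring $\int k\varphi_0=\iint k(\hat u)\,\zeta_0\cc$ for all $k$. It is supported in $[-C,C]$, and it is bounded in $W^{1,2}$ by \eqref{nondeg}. Moreover $\int\varphi_0=0$, $\int_0^\infty\varphi_0\ge c$, and
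\[
\Big|\int f(s_0\sigma)\varphi_0(\sigma)\,d\sigma\Big|=\Big|\iint\zeta_0\cc\,(v_{zz}-4v_z)\Big|\le C\|v_z\|_{L^2(\Sigma)}.
\]
After subtracting a bounded multiple of $\varphi_0$, we may thus assume that $\varphi$ has zero integral on each half-line. Its primitive $Q$ with $Q(0)=0$ is then supported in $[-C,C]$ and bounded in $W^{2,2}$.

Let $\zeta_1(\theta)$ be a bump supported in $|\theta|<\pi/8$ with $\langle\zeta_1\rangle=1$, and put $\phi=\chi\zeta_1Q(\hat u)$. In this sector, $\hat u$ and $-\hat u_z$ are comparable to $\lambda=s(z)/s_0$. So $\phi=0$ for $z\le z_0-C$. If $z_0\ge z_1+C$, a change of variables along each ray gives
\[
\iint f(u)\,\phi_z=-\int_0^\infty f(s_0\sigma)\varphi(\sigma)\,d\sigma+O(e^{z_0-z_2}).
\]
On the other hand, $\iint f(u)\phi_z=-\iint v_z\,\LL^*\phi$, where $\LL^*$ is the formal adjoint. On the unit strip at $z\ge z_0-C$,
\[
\|\phi\|_{W^{2,2}}\le C(\lambda+\lambda^{3/2})\le Ce^{-|z-z_0|}.
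\]
The negative half-line is treated in the same way, using a sector around $\theta=\pi/2$. By the Cauchy--Schwarz inequality,
\[
\beta(s(z_0))^2\le C\int_{z_1}^{z_2}e^{-|z-z_0|}\DD(z)\,dz+Ce^{z_0-z_2}\qquad(z_1+C\le z_0\le z_2).
\]

Divide this inequality and \eqref{WD} by $\tau(z_0)$, and integrate in $z_0$. Since $|\tau'|\le\tau/2$, and since bounded intervals contribute $O(1)$, we get
\[
\int_{z_1}^{z_2}\frac{\beta(s(z))^2+\WW}\tau\,dz\le C\int_{z_1}^{z_2}\frac\DD\tau\,dz+C .
\]
For large $T_0$, the error in \eqref{growth} is therefore at most $C+\frac12\int\DD/\tau$. The proposition follows, because $|(\log s)'|\le3$.
\end{proof}

\subsection{Construction of singular solutions}

We will use two elementary facts. If $|t-t'|\le a\le a'<b'$, then
\begin{equation}\label{shift}
|I_f(t;a',b')-I_f(t';a',b')|\le C,\qquad S_f(t';a',b')\le C\,S_f(t;a',b')+C .
\end{equation}
The first holds because the two truncated kernels differ by at most $C$ in $L^1$. The second holds because $\beta_f(t',s)\le C\beta_f(t,2s)$ for $s\ge a$.

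\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Theorem \ref{point} shows that \textbf{D} implies \eqref{est}. Suppose that \textbf{D} fails, and let $K$ be large. Then $I_f-K^{-2}S_f<-K$ at some level $t'$, on some interval in $(0,1]$. Inside that interval choose a shortest $[a,b]$ on which $I_f-K^{-2}S_f=-K$. By minimality,
\[
-K\le(I_f-K^{-2}S_f)(t';a',b)\le0\qquad\text{for all }a'\in[a,b].
\]
Apply the $L^2$ bound for the maximal Hilbert transform to $f\chi_{[t'-2a,t'+2a]}$. It gives a level $t$ with $|t-t'|\le a$ and $|I_f(t;a',a)|\le C$ for all $a'<a$. Put $\Gamma(a',b')=(I_f-CK^{-2}S_f)(t;a',b')$. By \eqref{shift}, for all $0<a'<b'\le b$,
\begin{equation}\label{Gamma}
\Gamma(a',b')\le K+C,\qquad\Gamma(a',b)\le C,\qquad\Gamma(a',b)\le C-K\ \text{ if }a'\le a .
\end{equation}

Let $T$ be a large absolute constant, and define $r\le1$ by $r^2Te^{-10}=b$. Let $u$ be given by Lemma \ref{exist} for the function $f(t+r^2\,\cdot)$. Then $r^2s(5)\in[b/2,2b]$. For large $K$ we have $c_1/(2K)\ge CK^{-2}$. So on any interval $[z_1,z_2]$ where $T_0\le\tau\le2K$, Proposition \ref{plane} gives
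\[
\tau(z_2)\ge\tau(z_1)-\frac1{4\pi}\Gamma\big(r^2s(z_2),r^2s(z_1)\big)-C_1 .
\]

Suppose that $\tau\ge T_0$ on $[5,z]$ and $\tau(z)\le2K$. There are two possibilities.
\begin{itemize}
\item[i.] $\tau\le2K$ on all of $[5,z]$. Then \eqref{Gamma} gives $\tau(z)\ge T-C$. If $r^2s(z)\le a$, it gives $\tau(z)\ge T-C+K/4\pi$.
\item[ii.] $\tau=2K$ somewhere in $[5,z]$. Starting from the last such point, we get $\tau(z)\ge2K-K/4\pi-C\ge K$.
\end{itemize}
We fix $T>T_0+C$. Then $\tau$ never drops to $T_0$, and $\liminf_{z\to\infty}\tau\ge K/4\pi$. In particular $\nabla u$ vanishes only at the origin; for $z\le5$ this follows from Lemma \ref{exist}.

Therefore $\tilde u(x)=t+r^2u(x/r)$ solves $\Delta\tilde u=f(\tilde u)$ a.e.\ in $B_r$. It satisfies
\[
r^{-2}\osc_{B_r}\tilde u\le CT,\qquad\|D^2\tilde u\|_{L^\infty(B_{r/2})}\ge cK .
\]
Since $K$ is arbitrary, \eqref{est} fails in the plane. Adding variables shows that it fails in every dimension.
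\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{level}}]
If the two conditions hold, then \eqref{D} holds at the level $t$, and Theorem \ref{point} applies.

Conversely, construct $\tilde u$ as above with $b=1$. Take $T$ large compared with $\sup_aI_f(t;a,1)$. By Proposition \ref{plane}, $\tau$ never drops to $T_0$, so $\tilde u$ is a solution with $\tilde u(0)=t$. If it is $C^{1,1}$ at the origin, then $\tau\le M$ for some $M$. The proposition then gives
\[
\frac{c_1}M\,S_f(t;a,1)-\frac1{4\pi}I_f(t;a,1)\le M+C\qquad\text{for all }0<a<1 .
\]
Since $I_f(t;a,1)$ is bounded above, both conditions follow.
\end{proof}

\textbf{Example.} Let $\alpha>0$. Let $f$ be even, continuous, compactly supported and smooth away from $0$, with
\[
f(t)=\frac{\sin\log|t|}{\big|\log|t|\big|^\alpha}\qquad\text{for }0<|t|<1/2 .
\]
Then $I_f(0;a,b)=0$, and $\beta_f(0,s)$ is comparable to $|\log s|^{-\alpha}$ for small $s$. At a level $t\ne0$, the scales $s\le|t|$ contribute $O(1)$ to $I_f$ and $S_f$, because $|f'(t)|\le C/|t|$. The larger scales are compared with the level $0$ by \eqref{shift}. So $I_f$ is uniformly bounded for every $\alpha$, while $S_f$ is bounded exactly when $\alpha>1/2$.

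Hence \eqref{est} holds in every dimension when $\alpha>1/2$. For $1/2<\alpha\le1$ the function $f$ is not Dini and $f'$ is not bounded below. When $\alpha\le1/2$, Theorem \ref{level} gives a solution with unbounded second derivatives, and the square function alone is responsible for it.

\end{document}
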